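\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\mysection}[1]{\section{#1}\setcounter{equation}{0}}
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\cF{\mathcal{F}}
\newcommand\cW{\mathcal{W}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Krylov-Safonov theorem for SPDEs]{On the Krylov-Safonov theorem for SPDEs with measurable gradient noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Harnack's inequality and H\"older estimates for parabolic SPDEs in nondivergence form in which no coefficient has any regularity. The leading coefficients are nonrandom, and the gradient noise is restricted only by the stochastic parabolicity condition. We also show that both estimates are false for predictable leading coefficients, even if the leading and the noise coefficients are H\"older continuous with exponents whose sum is less than one.
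\end{abstract}

\maketitle

\mysection{Introduction and main results}

Let $w^{1}_{t},w^{2}_{t},\dots$ be independent Wiener processes relative to a complete right-continuous filtration $\{\cF_{t}\}$ on a probability space $(\Omega,\cF,P)$. Fix $\delta\in(0,1)$ and $K\geq1$, and let $\bS_{\delta}$ be the set of symmetric $d\times d$ matrices with eigenvalues in $[\delta,\delta^{-1}]$. We are given a {\em nonrandom\/} Borel function $a=(a^{ij}_{t}(x))$ on $\bR^{d+1}$ with values in $\bS_{\delta}$. Summing over repeated indices, we put
$$
Lu=a^{ij}D_{ij}u,\quad |Du|_{a}^{2}=a^{ij}D_{i}uD_{j}u .
$$
Let $B_{r}=\{x\in\bR^{d}:|x|<r\}$ and
$$
Q_{r}=(4-r^{2},4]\times B_{r},\quad Q^{-}=(1,2]\times B_{1}.
$$
Thus $Q^{-}$ and $Q_{1}$ lie in $Q_{2}$, and $Q^{-}$ precedes $Q_{1}$ in time.

\begin{definition}
Let $C=(t_{1},t_{2}]\times B_{R}$. By $\cW(C)$ we denote the set of adapted random fields $u=u_{t}(x)$ that are continuous in $\bar C$ and satisfy
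\begin{equation}\label{eq}
du_{t}=(Lu_{t}+f_{t})\,dt+g^{k}_{t}\,dw^{k}_{t}
\end{equation}
in $C$ in the sense of distributions (see \cite{Kr11}), where $f$ is real-valued, $g$ is $\ell_{2}$-valued, both are predictable, and
$$
|D^{2}u|+|Du|^{2}+|f|+|g|^{2}\in L_{d+1}(C)\quad\text{(a.s.)}.
$$
When $u$ has to be specified, we write $f[u]$ and $g[u]$.
\end{definition}

\begin{definition}
A {\em gauge\/} is an adapted, nondecreasing, left-continuous process $\Gamma_{t}$ with $\Gamma_{0}=0$ (a positive $\Gamma_{0+}$ is allowed). We call $u\in\cW(Q_{2})$ a {\em solution with gauge\/} $\Gamma$ if, almost everywhere in $\Omega\times Q_{2}$,
\begin{equation}\label{strf}
|f|\leq K(|Du|+|u|+\Gamma_{t}),
\end{equation}
\begin{equation}\label{strg}
|g|^{2}\leq2(1-\delta)|Du|_{a}^{2}+K(u^{2}+\Gamma_{t}^{2}).
\end{equation}
\end{definition}

The basic example is the linear equation
\begin{equation}\label{lin}
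du=(a^{ij}D_{ij}u+b^{i}D_{i}u+cu+\bar f)\,dt+(\sigma^{ik}D_{i}u+\nu^{k}u+\bar g^{k})\,dw^{k}_{t},
\end{equation}
where $b,c,\sigma,\nu$ are bounded, predictable, and measurable in $x$, the matrix $2a-\sigma\sigma^{*}$ is uniformly positive definite, and $|\bar f|+|\bar g|\leq\Gamma_{t}$. Noise that depends nonlinearly on $(u,Du)$ is also allowed.

Our first two results extend the theorem of Krylov and Safonov \cite{KS} to these equations. H\"older norms are taken in the distance $|x-y|+|t-s|^{1/2}$.

\begin{theorem}\label{thH}
Let $u\geq0$ be a solution with gauge zero. Then for all $\lambda,q>0$
\begin{equation}\label{H1}
P\big(\sup_{Q^{-}}u>\lambda\inf_{Q_{1}}u\big)\leq N\lambda^{-\varkappa},
\end{equation}
\begin{equation}\label{H2}
E\sup_{Q^{-}}u^{q}\leq N_{q}E\inf_{Q_{1}}u^{q},
\end{equation}
where $\varkappa=\varkappa(d,\delta)>0$, $N=N(d,\delta,K)$, and $N_{q}=N_{q}(d,\delta,K)$.
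\end{theorem}

\begin{theorem}\label{thC}
There is $q_{0}=q_{0}(d,\delta,K)$ with the following property. Let $u$ be a solution with gauge $\Gamma$, let $q>0$, and set $\alpha=1/(2\max(q,q_{0}))$. Then
\begin{equation}\label{hol}
E\|u\|^{q}_{C^{\alpha}(Q_{1})}\leq N(d,\delta,K,q)\,E\big(\|u\|_{L_{1}(Q_{2})}+\Gamma_{4}\big)^{q}.
\end{equation}
\end{theorem}

Since predictability is the usual assumption on all coefficients of an SPDE, one may expect that the restriction on $a$ comes from the method. It does not. With a predictable $a$, equations without drift can imitate an arbitrarily large drift.

\begin{theorem}\label{thN}
Let $d=1$, $\beta_{1},\beta_{2}\geq0$, and $\beta_{1}+\beta_{2}<1$. Let $b$ and $V$ be smooth nonrandom functions on $[0,4]\times\bR$, $2\pi$-periodic in $x$, such that $\partial_{t}V=V''+bV'$. Then there are predictable $a^{n}_{t}(x)$ and nonrandom $\sigma^{n1}(x),\sigma^{n2}(x)$, smooth and $2\pi$-periodic in $x$, such that
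\begin{equation}\label{small}
\sup_{\omega,t}\|a^{n}_{t}-1\|_{C^{\beta_{1}}(\bR)}+\|\sigma^{n}\|_{C^{\beta_{2}}(\bR)}\to0
\end{equation}
and the solutions $u^{n}$ of
\begin{equation}\label{eqn}
du=a^{n}u''\,dt+\sigma^{nk}u'\,dw^{k}_{t},\quad u_{0}=V_{0},
\end{equation}
satisfy $\sup_{t\leq4}E\|u^{n}_{t}-V_{t}\|^{2}_{L_{2}(0,2\pi)}\to0$.

Moreover, there are coefficients of the same kind, satisfying \eqref{small}, for which the solutions with $u^{n}_{0}=\sin x$ obey $|u^{n}|\leq1$ and converge to $\sign(\sin x)$ in $L_{2}(\Omega\times(0,4)\times(0,2\pi))$.
\end{theorem}

The last sequence has no common modulus of continuity in $Q_{1}$, even in probability, and $1+u^{n}$ violates \eqref{H1} and \eqref{H2}. The same follows for any $d$ by adding dummy variables. The threshold $\beta_{1}+\beta_{2}=1$ is sharp. Indeed, for predictable $a\in C^{\beta_{1}}$ and $\sigma\in C^{\beta_{2}}$ with $\beta_{1},\beta_{2}\in(0,1)$ and $\beta_{1}+\beta_{2}>1$, H\"older estimates follow from Krylov's $L_{p}$-theory (Theorems 5.1 and 7.2 of \cite{Kr99}, with a suitable order $n\in(-1,0)$).

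As in \cite{KS}, Theorems \ref{thH} and \ref{thC} are a priori estimates, and we claim no uniqueness for measurable coefficients. They show, for instance, that if one mollifies the coefficients of $du=Lu\,dt+\sigma^{ik}D_{i}u\,dw^{k}_{t}$ and solves the Cauchy problem with bounded data, then the laws of the solutions are tight in $C((0,\infty)\times\bR^{d})$, and every limit point is carried by locally H\"older continuous functions.

The standard way to treat the term $\sigma^{ik}D_{i}u\,dw^{k}_{t}$ is to remove it. If $\sigma$ does not depend on $x$, the It\^o-Wentzell formula of \cite{Kr11} does this by a random shift, and \cite{KS} then applies to the homogeneous equation for each $\omega$, even if $a$ is random. For smooth $\sigma$ one can use a stochastic flow. In this way Agresti, Sauerbrey, and Veraar \cite{ASV} proved H\"older continuity, with a random exponent, for divergence form equations with $\sigma\in C^{3+\varepsilon}$. They list rough noise, a nonrandom exponent, and moment bounds as open problems. When $\sigma$ is only measurable, there is no flow of diffeomorphisms. For divergence form equations with such $\sigma$, Dareiotis and Gerencs\'er proved boundedness \cite{DG15}, a weak Harnack inequality, and almost sure continuity at each fixed point \cite{DG17}. H\"older estimates for equations without gradient noise are in \cite{KNP} and \cite{HWW}. We know of no published counterpart of \cite{KS} for measurable $\sigma$, and of no earlier counterexample.

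We do not remove the noise. Instead we integrate the equation against the transition probabilities of $L$ (Section \ref{s2}). The use of adjoint solutions as weights is familiar from \cite{FS} and \cite{Es}. It gives an energy estimate, and the deterministic Harnack inequality supplies a substitute for Sobolev's inequality. In Section \ref{s3} these are combined in Moser's iteration, with moments handled by Lenglart's inequality as in \cite{DG15}. The lower bound in Section \ref{s4} comes from an adapted barrier, by a computation resembling Neveu's proof of hypercontractivity \cite{Ne}. A known obstacle to H\"older estimates (see \cite{DG17}) is that the oscillation over a cylinder is not known at the time the cylinder begins. We overcome it in Section \ref{s5} by a good-$\lambda$ inequality in the manner of \cite{Bu}. Theorem \ref{thN} is proved in Section \ref{s6} by means of correctors, as in homogenization.

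Unless stated otherwise, $N$ denotes constants depending only on $d,\delta,K$, and stopping times take values in $[0,4]$. We write $C^{\tau}=C\cap\{t\leq\tau\}$. Suprema and oscillations over the empty set are zero, and infima are $+\infty$.

\mysection{An averaged version of the It\^o-Wentzell formula}\label{s2}

If $u\in\cW(C)$ and $\psi\in C^{2}(\bR)$, then $\psi(u)\in\cW(C)$ and
\begin{equation}\label{chain}
f[\psi(u)]=\psi'(u)f-\psi''(u)\big(|Du|_{a}^{2}-|g|^{2}/2\big),\quad g[\psi(u)]=\psi'(u)g .
\end{equation}
If also $h\in\cW(C)$ and $g[h]=0$, then $hu\in\cW(C)$ and
\begin{equation}\label{prod}
f[hu]=hf[u]+uf[h]-2a^{ij}D_{i}hD_{j}u,\quad g[hu]=hg[u].
\end{equation}
To see this, mollify in $x$, apply It\^o's formula at each point, integrate against a test function using the stochastic Fubini theorem of \cite{Kr11}, and pass to the limit.

\begin{lemma}\label{lemT}
There are nonrandom Borel probability kernels $T_{t,s}(x,dy)$ on $\bR^{d}$, $0\leq s\leq t\leq5$, and a constant $\kappa=\kappa(d,\delta)\geq1$ such that $T_{t,t}$ is the identity, $T_{t,s}=T_{t,r}T_{r,s}$ for $s\leq r\leq t$, and:

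(i) For $\phi\in C^{\infty}_{0}$ and $s\leq t$ we have $T_{t,s}\phi=\phi+\int_{s}^{t}T_{t,r}L_{r}\phi\,dr$;

(ii) For Borel $\phi\geq0$ on $\bR^{d+1}$ we have $\int_{0}^{t}T_{t,s}\phi_{s}(x)\,ds\leq N\|\phi\|_{L_{d+1}}$;

(iii) For Borel $\phi\geq0$ on $\bR^{d}$, $s<t\leq4$, and $|x|\leq2$ we have
$$
T_{t,s}\phi(x)\leq N(t-s)^{-\kappa}T_{5,s}\phi(0).
$$
\end{lemma}

Proof. First let $a$ be smooth, and for bounded continuous $\phi$ let $v_{t}=T_{t,s}\phi$ be the bounded solution of $\partial_{t}v=Lv$ with $v_{s}=\phi$. Then (i) is classical, and (ii) is the Aleksandrov-Krylov estimate (Chapter 2 of \cite{Kr80}). If $\phi\geq0$, the Harnack inequality of \cite{KS} gives $v_{s+h}(x)\leq Nv_{s+2h}(x)$ for all $h>0$. Start with $h=t-s$ and double $h$ as long as $h<1/4$. We arrive at a time in $[s+1/4,9/2]$, and one more application of Harnack's inequality leads to the point $(5,0)$. This proves (iii).

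In the general case take mollifications $a^{n}$ of $a$. For $\phi\in C^{\infty}_{0}$, the functions $T^{n}_{t,s}\phi(x)$ are equicontinuous in $(s,t,x)$ by (i) and the H\"older estimate of \cite{KS}. Also $\int|y-x|^{2}T^{n}_{t,s}(x,dy)\leq N$. Hence there are probability kernels $T_{t,s}$ such that, along a subsequence, $T^{n}_{t,s}\phi\to T_{t,s}\phi$ locally uniformly for all bounded continuous $\phi$. The composition rule, (ii), and (iii) pass to the limit for continuous $\phi$, and therefore hold for Borel $\phi$. Property (i) passes to the limit by (ii), because $a^{n}\to a$ locally in $L_{d+1}$. The lemma is proved.

\medskip
We fix these kernels and put
$$
\mu_{s}(dy)=T_{5,s}(0,dy),\quad\mu(ds\,dy)=\mu_{s}(dy)\,ds,\quad 0<s\leq4.
$$
The total mass of $\mu$ is $4$. By (i) and (iii), $\mu$ charges every nonempty open subset of $Q_{2}$. By (ii), for any $p>0$,
\begin{equation}\label{leb}
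\|\phi\|_{L_{p}(C,\mu)}\leq N^{1/p}\|\phi\|_{L_{p(d+1)}(C)}.
\end{equation}

The next formula replaces the It\^o-Wentzell formula. The field is evaluated on the law of a diffusion running backward in time, rather than on a trajectory.

\begin{lemma}\label{lemD}
Let $t_{2}\leq4$, and let $v\in\cW((0,t_{2}]\times B_{3})$ vanish for $t=0$ and for $|x|\geq2$. Then for any $t\leq5$ and $x$, with probability one, for all $r\leq t\wedge t_{2}$,
\begin{equation}\label{duh}
T_{t,r}v_{r}(x)=\int_{0}^{r}T_{t,s}f_{s}[v](x)\,ds+\int_{0}^{r}T_{t,s}g^{k}_{s}[v](x)\,dw^{k}_{s}.
\end{equation}
\end{lemma}

Proof. Let the superscript $(\varepsilon)$ denote mollification in $x$, and take $l>2+d/2$. Then $v^{(\varepsilon)}$ is a continuous semimartingale in $W^{l}_{2}(\bR^{d})$. By (i), $s\to T_{t,s}(x,\cdot)$ is a nonrandom Lipschitz curve in the dual space, with derivative $\phi\to-T_{t,s}L_{s}\phi(x)$. The product rule gives \eqref{duh} with
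$$
v^{(\varepsilon)},\quad f^{(\varepsilon)}+(Lv)^{(\varepsilon)}-Lv^{(\varepsilon)},\quad g^{(\varepsilon)}
$$
in place of $v,f,g$. As $\varepsilon\downarrow0$, these functions converge (a.s.) to $v,f,g$ uniformly, in $L_{d+1}$, and in $L_{2d+2}(\ell_{2})$, respectively. By (ii) and the inequality $|T_{t,s}g|^{2}\leq T_{t,s}|g|^{2}$, both integrals converge uniformly in $r$ in probability. The lemma is proved.

\begin{lemma}\label{lemS}
Let $\chi=1+1/(2\kappa)$. For Borel $\Theta\geq0$ we have
$$
\Big\|\int_{0}^{t}T_{t,s}\Theta_{s}(x)\,ds\Big\|_{L_{\chi}(Q_{2},\mu)}\leq N\int\Theta\,d\mu .
$$
\end{lemma}

Proof. Since $\mu_{t}(T_{t,s}\Theta_{s})=\mu_{s}(\Theta_{s})$, property (iii) yields
$$
\int_{B_{2}}(T_{t,s}\Theta_{s})^{\chi}\,d\mu_{t}\leq N(t-s)^{-1/2}\mu_{s}(\Theta_{s})^{\chi}.
$$
Integrate over $t\in(s,4)$ and use Minkowski's inequality in $s$. The lemma is proved.

\medskip
We also need Lenglart's inequality, with a constant tending to one for small exponents.

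\begin{lemma}\label{lemL}
Let $X_{t}$ and $A_{t}$ be adapted nondecreasing processes starting at zero, with $A$ left-continuous. Suppose that $EX_{\tau'}\leq EA_{\tau'}$ for all stopping times $\tau'\leq\tau$. Then, for $\vartheta\in(0,1)$,
$$
EX_{\tau}^{\vartheta}\leq c(\vartheta)EA_{\tau}^{\vartheta},\quad c(\vartheta)=\vartheta^{-\vartheta}/(1-\vartheta).
$$
\end{lemma}

Proof. Taking $\tau'=\tau\wedge\inf\{t:A_{t}>\vartheta\lambda\}$, we find
$$
P(X_{\tau}>\lambda)\leq\lambda^{-1}E(A_{\tau}\wedge\vartheta\lambda)+P(A_{\tau}>\vartheta\lambda).
$$
Multiply by $\vartheta\lambda^{\vartheta-1}$ and integrate over $\lambda>0$. The lemma is proved.

\mysection{A local estimate of the maximum}\label{s3}

\begin{definition}
We call $u\in\cW(C)$ a {\em subsolution in $C^{\tau}$ with gauge\/} $\Gamma$ if \eqref{strg} and the inequality $f\leq K(|Du|+u+\Gamma_{t})$ hold almost everywhere on $C^{\tau}\cap\{u>0\}$.
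\end{definition}

\begin{theorem}\label{thM}
Let $C=(t_{1},t_{2}]\times B_{R}\subset Q_{2}$ and $C_{0}=(t_{1}',t_{2}]\times B_{R'}$, where $t_{1}<t_{1}'$ and $R'<R$. Let $u$ be a subsolution in $C^{\tau}$ with gauge $\Gamma$. Then for any $p,s>0$
\begin{equation}\label{max}
E\sup_{C_{0}^{\tau}}u_{+}^{p}\leq NE\big(\|u_{+}\|_{L_{s}(C^{\tau},\mu)}+\Gamma_{\tau}\big)^{p},
\end{equation}
where $N=N(d,\delta,K,p,s,C,C_{0})$. The same holds with Lebesgue measure in place of $\mu$.
\end{theorem}

Proof. The last assertion follows from \eqref{max} and \eqref{leb}. We may assume that $\tau\leq t_{2}$. By stopping when $\max_{x}u_{t}$ exceeds a large constant, we may also assume that $u_{+}$ is bounded in $\Omega\times C^{\tau}$. Let $C_{\rho}$, $\rho\in[0,1]$, be the cylinders interpolating linearly between $C_{0}$ and $C_{1}=C$, and set
$$
Y_{t}(q,\rho)=\Big(\int_{C_{\rho}^{t}}u_{+}^{q}\,d\mu+\Gamma_{t}^{q}\Big)^{1/q}.
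$$

{\em Step 1.} Fix $q\geq6$ and $\rho<\rho'$, and put $\Delta=\rho'-\rho$. In Steps 1 and 2 the constants do not depend on $q$ or $\Delta$. Take a smooth nonrandom $\zeta$ with values in $[0,1]$ that equals one in $C_{\rho}$, vanishes near the parabolic boundary of $C_{\rho'}$, and satisfies $|\partial_{t}\zeta|+|D\zeta|^{2}+|D^{2}\zeta|\leq N\Delta^{-2}$. We extend it by zero. Define
$$
U=u_{+}^{q/2},\quad\bar U=(u_{+}\vee\Gamma)^{q/2}I_{C_{\rho'}},\quad
A_{t}=\int_{C^{t}}\zeta^{2}|DU|^{2}\,d\mu+Y^{q}_{t}(q,\rho').
$$
Observe that $\int_{C^{t}}\bar U^{2}\,d\mu\leq4Y_{t}^{q}(q,\rho')$. By \eqref{chain}, in $C^{\tau}_{\rho'}$ we have
\begin{equation}\label{fU}
f[U]\leq K|DU|+Nq^{2}\bar U,\quad|g[U]|^{2}\leq2(1-\delta)|DU|_{a}^{2}+Nq^{2}\bar U^{2}.
\end{equation}
Hence, by \eqref{chain}, \eqref{prod}, and Young's inequality, for $t\leq\tau$,
\begin{align*}
f[\zeta^{2}U^{2}]&=\zeta^{2}\big(2Uf[U]-2|DU|_{a}^{2}+|g[U]|^{2}\big)\\
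&\quad+U^{2}(\partial_{t}-L)\zeta^{2}-8\zeta Ua^{ij}D_{i}\zeta D_{j}U\\
&\leq-\delta^{2}\zeta^{2}|DU|^{2}+N(q/\Delta)^{2}\bar U^{2}.
\end{align*}
Apply Lemma \ref{lemD} to $\zeta^{2}U^{2}$ with $(t,x)=(5,0)$. The left-hand side of \eqref{duh} is nonnegative. After localizing the stochastic integral, we get, for any stopping time $\tau'\leq\tau$,
\begin{equation}\label{en}
EA_{\tau'}\leq N(q/\Delta)^{2}EY^{q}_{\tau'}(q,\rho').
\end{equation}

{\em Step 2.} Let $v=\zeta^{2}U$. By \eqref{fU} and \eqref{prod},
$$
\Theta:=\big((f[v])_{+}^{2}+|g[v]|^{2}\big)I_{t\leq\tau'}\leq N(q/\Delta)^{4}\big(\zeta^{2}|DU|^{2}+\bar U^{2}\big)I_{t\leq\tau'}.
$$
For $(t,x)\in C$ use \eqref{duh} with $r=t\wedge\tau'$. On the event $\{t\leq\tau'\}$ its left-hand side is $v_{t}(x)\geq0$. Jensen's inequality and the Burkholder-Davis-Gundy inequality give
$$
EI_{t\leq\tau'}v_{t}^{2\chi}(x)\leq NE\Big(\int_{0}^{t}T_{t,r}\Theta_{r}(x)\,dr\Big)^{\chi}.
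$$
We integrate with respect to $\mu$, apply Lemma \ref{lemS} for each $\omega$, and use that $\Gamma^{q}_{t}\leq A_{t}$. The result is
\begin{equation}\label{sob}
EY^{q\chi}_{\tau'}(q\chi,\rho)\leq N(q/\Delta)^{4\chi}EA^{\chi}_{\tau'}.
\end{equation}

{\em Step 3.} Suppose that $\vartheta:=p/q\leq1/2$. Applying Lemma \ref{lemL} to \eqref{sob} with exponent $\vartheta/\chi$, and to \eqref{en} with exponent $\vartheta$, we obtain
\begin{equation}\label{step}
EY^{p}_{\tau}(q\chi,\rho)\leq c(\vartheta/\chi)c(\vartheta)\big(N(q/\Delta)^{6}\big)^{\vartheta}EY^{p}_{\tau}(q,\rho').
\end{equation}
Let $q_{*}=\max(6,2p,2s)$ and $0\leq\rho<\rho'\leq1$. We iterate \eqref{step} with $q=q_{*}\chi^{j}$ and the parameters $\rho+2^{-j}(\rho'-\rho)$, $j=0,1,\dots$. Since $\ln c(\vartheta)=O(\vartheta\ln(1/\vartheta))$ as $\vartheta\downarrow0$, the product of the constants converges. Also $u$ is continuous and $\mu$ charges open sets. By Fatou's lemma,
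$$
\varphi(\rho):=E\sup_{C^{\tau}_{\rho}}u_{+}^{p}\leq N(\rho'-\rho)^{-N}EY^{p}_{\tau}(q_{*},\rho').
$$
Finally, $\|u_{+}\|_{L_{q_{*}}}\leq(\sup u_{+})^{1-s/q_{*}}\|u_{+}\|_{L_{s}}^{s/q_{*}}$, so by Young's inequality
$$
\varphi(\rho)\leq\varphi(\rho')/2+N(\rho'-\rho)^{-N}E\big(\|u_{+}\|_{L_{s}(C^{\tau},\mu)}+\Gamma_{\tau}\big)^{p}.
$$
The function $\varphi$ is bounded. Iterating along $\rho_{j}=1-\varepsilon^{j}$, with $\varepsilon<1$ so close to one that $2\varepsilon^{N}>1$, we arrive at \eqref{max}. The theorem is proved.

\mysection{Proof of Theorem \protect\ref{thH}}\label{s4}

Introduce
$$
\hat Q^{-}=(1/2,2]\times B_{3/2},\quad\hat Q^{+}=(5/2,4]\times B_{3/2}.
$$
We use two more deterministic facts.

(A) (See \cite{DKL}.) For any bounded Borel $\phi$, the equation
\begin{equation}\label{pucci}
\partial_{t}h=\inf_{\bar a\in\bS_{\delta}}\bar a^{ij}D_{ij}h+\phi
\end{equation}
has a unique solution $h\in W^{1,2}_{2d+2}(Q_{2})$ vanishing on the parabolic boundary of $Q_{2}$. By the Aleksandrov-Krylov maximum principle, $h\geq0$ if $\phi\geq0$. By the same principle, the restriction of $h$ to $Q_{2}^{t}$ depends only on that of $\phi$, and this dependence is continuous from $L_{d+1}$ to the uniform norm.

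(B) (See \cite{Kr12}, and \cite{FS} for elliptic equations.) There are $\gamma_{0}\in(0,1)$ and $N$, depending only on $d$ and $\delta$, with the following property. If $h\in W^{1,2}_{d+1}(Q_{2})$, $h\geq0$, and $\partial_{t}h-\bar a^{ij}D_{ij}h=\phi\geq0$ for a measurable $\bS_{\delta}$-valued $\bar a$, then
$$
\|\phi\|_{L_{\gamma_{0}}(\hat Q^{-})}\leq N\inf_{\hat Q^{+}}h .
$$
(One passes from standard cylinders to ours by covering and the growth lemma of \cite{KS}.)

Set $\theta=\delta/4$ and $\gamma=\gamma_{0}\theta/2$.

\begin{lemma}\label{lemW}
Let $v\in\cW(Q_{2})$, and let $\tau_{1}\leq\tau_{2}$ be stopping times. Suppose that for $\tau_{1}<t\leq\tau_{2}$
\begin{equation}\label{sup}
v\geq0,\quad f[v]\geq-K(|Dv|+v),\quad|g[v]|^{2}\leq2(1-\delta)|Dv|_{a}^{2}+Kv^{2}.
\end{equation}
Put $Y=\|vI_{\tau_{1}<t\leq\tau_{2}}\|_{L_{\gamma}(\hat Q^{-})}$. Then for any $\varepsilon>0$
$$
P\big(Y>0,\ \inf_{Q_{1}^{\tau_{2}}}v<\varepsilon Y\big)\leq N\varepsilon^{\theta}P(\tau_{1}<2).
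$$
\end{lemma}

Proof. Adding a positive constant to $v$ preserves \eqref{sup} and does not decrease $Y$. Since we can afterwards send this constant to zero, we may assume that $v$ is bounded away from zero for $\tau_{1}<t\leq\tau_{2}$. Below, $v^{-\theta}$ means $\psi(v)$, where $\psi\in C^{2}(\bR)$ is positive and agrees with this power on the range just described.

Let $I$ be the indicator of $\hat Q^{-}\cap\{\tau_{1}<t\leq\tau_{2}\}$. For each $\omega$ solve \eqref{pucci} with $\phi=v^{\theta/2}I$. By (A), the solution $h$ is adapted and nonnegative, and it vanishes for $t\leq\tau_{1}$. Furthermore $h\in\cW(Q_{2})$, $g[h]=0$, and $f[h]\leq\phi$. By (B),
\begin{equation}\label{hlow}
Y^{\theta/2}\leq Nh\quad\text{in }\hat Q^{+}.
\end{equation}

Consider $W=h^{2}v^{-\theta}$. Both $W$ and $DW$ have zero trace on the lateral boundary, so the extension of $W$ by zero satisfies the assumptions of Lemma \ref{lemD}. For $\tau_{1}<t\leq\tau_{2}$, formula \eqref{chain} and \eqref{sup} give
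\begin{equation}\label{neg}
f[v^{-\theta}]\leq v^{-\theta}\big(\theta K|Dv|/v-\theta\delta|Dv|_{a}^{2}/v^{2}+N\big).
\end{equation}
By \eqref{prod},
\begin{align*}
f[W]&\leq h^{2}f[v^{-\theta}]+2hv^{-\theta}\phi-2v^{-\theta}|Dh|_{a}^{2}+4\theta hv^{-\theta-1}a^{ij}D_{i}hD_{j}v\\
&\leq h^{2}f[v^{-\theta}]+2W^{1/2}I+2\theta^{2}W|Dv|_{a}^{2}/v^{2}.
\end{align*}
Since $2\theta^{2}=\theta\delta/2$, the negative term in \eqref{neg} absorbs the other gradient terms. Thus $f[W]\leq I+N_{1}W$ for $t\leq\tau_{2}$, with $N_{1}=N_{1}(d,\delta,K)$. We apply Lemma \ref{lemD} to $e^{-(N_{1}+1)t}W$ at the point $(5,0)$, localize, and obtain
\begin{equation}\label{EW}
E\int_{Q_{2}^{\tau_{2}}}W\,d\mu\leq NE\int I\,d\mu\leq NP(\tau_{1}<2).
\end{equation}

Now $Y$ is $\cF_{2}$-measurable, and it vanishes unless $\tau_{1}<2$. Hence $z=Y^{\theta}v^{-\theta}$ belongs to $\cW(\hat Q^{+})$. By \eqref{sup} and \eqref{neg}, it is a subsolution in $(\hat Q^{+})^{\tau_{2}}$ with gauge zero and a larger $K$. By \eqref{hlow}, $z\leq NW$ there. Theorem \ref{thM} with $p=s=1$ and \eqref{EW} yield
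$$
E\sup_{Q_{1}^{\tau_{2}}}z\leq NP(\tau_{1}<2).
$$
It remains to use Chebyshev's inequality. The lemma is proved.

\medskip
{\bf Proof of Theorem \ref{thH}.} Let $Y_{t}$ be the norm of $u$ in $L_{\gamma}((\hat Q^{-})^{t})$, and let $Y=Y_{2}$. The process $Y_{t}$ is adapted, continuous, and nondecreasing.

Take $\lambda>0$, and use Lemma \ref{lemW} with $\tau_{2}=4$ and $\tau_{1}=4\wedge\inf\{t:Y_{t}\geq\lambda/2\}$. If $Y>\lambda$, then the norm of $uI_{t>\tau_{1}}$ in $L_{\gamma}(\hat Q^{-})$ is at least $c\lambda$, where $c=(1-2^{-\gamma})^{1/\gamma}$. Therefore
$$
P(Y>\lambda)\leq P\big(\inf_{Q_{1}}u\geq\varepsilon c\lambda\big)+N\varepsilon^{\theta}P(Y\geq\lambda/2).
$$
Choose $\varepsilon$ so that $N\varepsilon^{\theta}2^{q}=1/2$, integrate against $q\lambda^{q-1}d\lambda$ over $(0,n)$, and let $n\to\infty$. We get $EY^{q}\leq N_{q}E\inf_{Q_{1}}u^{q}$. Together with Theorem \ref{thM} for the pair $\hat Q^{-},Q^{-}$, this proves \eqref{H2}.

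To prove \eqref{H1}, let $\pi_{j}=2\wedge\inf\{t:Y_{t}\geq2^{j}\}$ for integer $j$. By the Cauchy-Schwarz inequality,
$$
\Big(\int_{(\hat Q^{-})^{\pi_{j}}}u^{\gamma/2}\,dxdt\Big)^{2}\leq N\Big(\sum_{i\leq j}2^{i\gamma/2}(\pi_{i}-\pi_{i-1})^{1/2}\Big)^{2}
\leq N\sum_{i\leq j}2^{(i+j)\gamma/2}(\pi_{i}-\pi_{i-1}).
$$
Theorem \ref{thM} with $p=\gamma$ and $s=\gamma/2$ now gives
$$
\sum_{j}2^{-j\gamma}E\sup_{(Q^{-})^{\pi_{j}}}u^{\gamma}\leq NE\sum_{i}(\pi_{i}-\pi_{i-1})\leq N.
$$
If $2^{j-1}\leq Y<2^{j}$, then $\pi_{j}=2$. If $Y=0$, then $u=0$ in $Q^{-}$. It follows that
$$
P\big(\sup_{Q^{-}}u>\lambda^{1/2}Y\big)\leq N\lambda^{-\gamma/2}.
$$
On the other hand, Lemma \ref{lemW} with $\tau_{1}=0$ and $\tau_{2}=4$ shows that
$$
P\big(\inf_{Q_{1}}u<\lambda^{-1/2}Y\big)\leq N\lambda^{-\theta/2}.
$$
Since $\gamma<\theta$, we obtain \eqref{H1} with $\varkappa=\gamma/2$. The theorem is proved.

\mysection{Proof of Theorem \protect\ref{thC}}\label{s5}

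The point of the next lemma is that the contraction factor is small compared with the volume of the smaller cylinder. This is achieved by taking a high moment.

\begin{lemma}\label{lemO}
There are $\rho\in(0,1/2]$ and $q_{0}\geq d+4$, depending only on $d,\delta,K$, with the following property. Let $u\in\cW(Q_{2})$, let $\Gamma$ be a gauge, and suppose that in $Q_{2}^{\tau}$
\begin{equation}\label{str2}
|f|\leq K(|Du|+\Gamma_{t}),\quad|g|^{2}\leq2(1-\delta)|Du|_{a}^{2}+K\Gamma_{t}^{2}.
\end{equation}
Then for any $q\geq q_{0}$
\begin{equation}\label{oscq}
E\big(\osc_{Q_{\rho}^{\tau}}u\big)^{q}\leq(\rho/2)^{d+3}E\big(\osc_{Q_{2}^{\tau}}u\big)^{q}+N(d,\delta,K,q)E\Gamma_{\tau}^{q}.
\end{equation}
\end{lemma}

Proof. Take $\rho,\eta\in(0,1/2]$ and $\eta'\in(0,\eta/8]$, to be chosen later, and take $\lambda>0$. Put $t_{0}=4-4\rho^{2}$ and $\bar\Gamma=\eta'\lambda$. For $t\geq t_{0}$, let $M_{t}$ and $m_{t}$ be the maximum and the minimum of $u$ over $[t_{0},t]\times\bar B_{2}$, and let $O_{t}=M_{t}-m_{t}$. Define
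\begin{align*}
\tau_{2}&=(\tau\vee t_{0})\wedge\inf\{t\geq t_{0}:O_{t}>\lambda\ \text{or}\ \Gamma_{t}>\bar\Gamma\},\\
\tau_{1}&=\tau_{2}\wedge\inf\{t\geq t_{0}:O_{t}\geq(1-\eta)\lambda\},
\end{align*}
and $A=\{\tau_{1}<\tau_{2}\}$. We claim that
\begin{equation}\label{claim}
P\big(\osc_{Q_{\rho}^{\tau_{2}}}u>(1-\eta/2)\lambda\big)\leq N_{1}\big(\rho^{4d+13}+\eta'/\eta+\eta^{\theta}\big)P(A),
\end{equation}
where $N_{1}=N_{1}(d,\delta,K)\geq1$.

Outside $A$ the oscillation in \eqref{claim} is at most $(1-\eta)\lambda$. On $A$, for $\tau_{1}<t\leq\tau_{2}$, we have
\begin{equation}\label{range}
\Gamma_{t}\leq\bar\Gamma,\quad m_{\tau_{1}}-\eta\lambda\leq u\leq M_{\tau_{1}}+\eta\lambda .
\end{equation}
We split $A$ into $A_{1}=A\cap\{\tau_{1}>t_{0}\}$ and $A_{2}=A\cap\{\tau_{1}=t_{0}\}$.

On $A_{1}$ we have $O_{\tau_{1}}=(1-\eta)\lambda$, and we show that larger values have no time to travel from the boundary to $Q_{\rho}$. Take $\psi\in C^{2}(\bR)$ vanishing on $(-\infty,0]$ such that
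$$
0\leq\psi'\leq1,\quad0\leq\psi''\leq2/\bar\Gamma,\quad\psi(r)\geq r-\bar\Gamma .
$$
Set $z=I_{A_{1}}I_{t>\tau_{1}}\psi(u-M_{\tau_{1}})$. Since $A_{1}\in\cF_{\tau_{1}}$ and $u\leq M_{\tau_{1}}$ at time $\tau_{1}$, we have $z\in\cW(Q_{2})$. By \eqref{chain} and \eqref{str2}, $z$ is a subsolution in $Q_{2}^{\tau_{2}}$ with gauge $\bar\Gamma I_{A_{1}}I_{t>\tau_{1}}$ and with $2K$ in place of $K$. It vanishes for $t\leq t_{0}$, and $z\leq\eta\lambda I_{A_{1}}$ for $t\leq\tau_{2}$ by \eqref{range}. Theorem \ref{thM} with Lebesgue measure, $p=1$, and $s=2/(4d+13)$ gives
$$
E\sup_{Q_{1}^{\tau_{2}}}z\leq N(\rho^{4d+13}\eta+\eta')\lambda P(A_{1}).
$$
If $\sup_{Q_{1}^{\tau_{2}}}z\leq\eta\lambda/8$, then, on $A_{1}$, we have $u\leq M_{\tau_{1}}+\eta\lambda/4$ in $Q_{\rho}^{\tau_{2}}$. The same argument applies to $-u$. So the oscillation is at most $(1-\eta/2)\lambda$ on $A_{1}$, except on an event of probability at most $N(\rho^{4d+13}+\eta'/\eta)P(A_{1})$.

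On $A_{2}$ we use Lemma \ref{lemW}. Consider
$$
v^{+}=M_{t_{0}}+\eta\lambda+\bar\Gamma-u,\quad v^{-}=u-m_{t_{0}}+\eta\lambda+\bar\Gamma .
$$
By \eqref{range}, $v^{\pm}\geq\bar\Gamma$ for $t_{0}<t\leq\tau_{2}$, so both functions satisfy \eqref{sup} there. Their sum does not depend on $(t,x)$ and lies between $\lambda$ and $(1+3\eta)\lambda$. Rescale $Q_{2\rho}$ parabolically onto $Q_{2}$, so that $Q_{\rho}$ becomes $Q_{1}$. This preserves \eqref{sup}. Since $A_{2}\in\cF_{t_{0}}$, we may use the lemma under the measure $P(\,\cdot\,|A_{2})$.

If $Q_{\rho}^{\tau_{2}}$ is not empty, then one of the rescaled functions $v^{\pm}$ is at least $\lambda/2$ on half of $\hat Q^{-}$, so its norm $Y$ is at least $\lambda/N$. Except on an event of probability at most $N\eta^{\theta}P(A_{2})$, this function is at least $4\eta\lambda$ in $Q_{\rho}^{\tau_{2}}$. In that case
$$
\osc_{Q_{\rho}^{\tau_{2}}}u=(v^{+}+v^{-})-\inf_{Q_{\rho}^{\tau_{2}}}v^{+}-\inf_{Q_{\rho}^{\tau_{2}}}v^{-}\leq(1-\eta)\lambda .
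$$
This proves \eqref{claim}.

We now choose the parameters. Put $\varepsilon=2^{-4}(\rho/2)^{4d+12}$, and fix $\rho$ so small that $N_{1}\rho^{4d+13}\leq\varepsilon/3$. Given $q$, define $\eta$ by $(1-\eta)^{q}=\varepsilon$, and set $\eta'=\eta\varepsilon/(8N_{1})$. If $q_{0}$ is large and $q\geq q_{0}$, then $\eta\leq1/2$ and $N_{1}\eta^{\theta}\leq\varepsilon/3$. Hence the right-hand side of \eqref{claim} is at most $\varepsilon P(A)$.

Let $O$ be the oscillation of $u$ over $Q_{2}^{\tau}$. Then $A\subset\{O\geq(1-\eta)\lambda\}$. If $O\leq\lambda$ and $\Gamma_{\tau}\leq\bar\Gamma$, then $\tau_{2}=\tau\vee t_{0}$. Therefore, for all $\lambda>0$,
$$
P\big(\osc_{Q_{\rho}^{\tau}}u>(1-\eta/2)\lambda\big)\leq P(O>\lambda)+P(\Gamma_{\tau}>\eta'\lambda)+\varepsilon P(O\geq(1-\eta)\lambda).
$$
Integration against $q\lambda^{q-1}d\lambda$ yields
$$
E\big(\osc_{Q_{\rho}^{\tau}}u\big)^{q}\leq(1-\eta/2)^{q}\big(2EO^{q}+(\eta')^{-q}E\Gamma_{\tau}^{q}\big).
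$$
Since $(1-\eta/2)^{4}\leq1-\eta$, we have $2(1-\eta/2)^{q}\leq2\varepsilon^{1/4}=(\rho/2)^{d+3}$. The lemma is proved.

\medskip
{\bf Proof of Theorem \ref{thC}.} Define a new gauge by
$$
\hat\Gamma_{t}=\Gamma_{t}+\sup_{Q_{3/2}^{t}}|u|.
$$
In $Q_{3/2}$, conditions \eqref{str2} hold with $\hat\Gamma$ in place of $\Gamma$. Theorem \ref{thM}, applied to $u$ and $-u$, shows that $E\hat\Gamma_{4}^{q}$ is dominated by the right-hand side of \eqref{hol}.

Let $q\geq q_{0}$, and let $\tau$ be a stopping time. For $(t_{0},x_{0})\in\bar Q_{1}$ and $r\leq1/4$, denote by $\omega(r)$ the $q$th moment of the oscillation of $u$ over
\begin{equation}\label{cyl}
\big((t_{0}-4r^{2},t_{0}]\times(x_{0}+B_{2r})\big)^{\tau}\subset Q_{3/2}.
\end{equation}
Parabolic scaling preserves \eqref{str2} if the gauge is multiplied by $r$. So Lemma \ref{lemO} gives
$$
\omega(r\rho/2)\leq(\rho/2)^{d+3}\omega(r)+Nr^{q}E\hat\Gamma_{\tau}^{q}.
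$$
Here and below $N$ also depends on $q$. Since $q\geq d+4$, it follows that $\omega(r)\leq Nr^{d+3}E\hat\Gamma_{\tau}^{q}$.

For each $j\geq5$ there is a nonrandom set of at most $N2^{j(d+2)}$ points $(t_{0},x_{0})$ such that any two points of $Q_{1}^{\tau}$ at parabolic distance at most $2^{-j}$ lie in one of the corresponding sets \eqref{cyl} with $r=2^{3-j}$. With $\alpha=1/(2q)$ we conclude that
\begin{equation}\label{fin}
E\|u\|^{q}_{C^{\alpha}(Q_{1}^{\tau})}\leq N\Big(1+\sum_{j\geq5}2^{j\alpha q}2^{j(d+2)}2^{-j(d+3)}\Big)E\hat\Gamma_{\tau}^{q}\leq NE\hat\Gamma_{\tau}^{q}.
\end{equation}
Taking $\tau=4$ proves \eqref{hol} for $q\geq q_{0}$. For smaller $q$, apply Lemma \ref{lemL} to \eqref{fin} written with $q_{0}$. The theorem is proved.

\mysection{Proof of Theorem \protect\ref{thN}}\label{s6}

An oscillating $\sigma$ creates small ripples in $u$ whose second derivative is large and proportional to $u'$. A predictable $a$ can be correlated with these ripples, and then $(a-1)u''$ acts as a drift.

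In this section $N$ and the symbols $O(\cdot)$ depend only on $b$ and $V$. Integrals in $x$ are taken over $(0,2\pi)$, and $n$ is a large integer, usually dropped from the notation.

{\em Step 1. The coefficients.} Choose $\gamma_{i}>\beta_{i}$ with $\gamma_{1}+\gamma_{2}=1$, and put
$$
\varepsilon_{i}=n^{-\gamma_{i}},\quad\ell=\ln n,\quad\sigma^{1}=\varepsilon_{2}\cos nx,\quad\sigma^{2}=\varepsilon_{2}\sin nx .
$$
Note that $n\varepsilon_{1}\varepsilon_{2}=1$. Let $Z=(Z^{1},Z^{2})$ solve $dZ^{k}=-n^{2}Z^{k}\,dt+n\,dw^{k}_{t}$ with $Z_{0}=0$, and let
$$
Y=Z^{1}\cos nx+Z^{2}\sin nx .
$$
Then $Y''=-n^{2}Y$ and $dY=Y''\,dt+n\varepsilon_{2}^{-1}\sigma^{k}\,dw^{k}_{t}$. Let $H$ be the periodic solution of
$$
\partial_{t}H=H''+2Y^{2}-1,\quad H_{0}=0.
$$
We have
$$
2Y^{2}-1=|Z|^{2}-1+\big((Z^{1})^{2}-(Z^{2})^{2}\big)\cos2nx+2Z^{1}Z^{2}\sin2nx .
$$
So $H=\bar H_{t}+A^{1}_{t}\cos2nx+A^{2}_{t}\sin2nx$, where $|A^{k}_{t}|\leq n^{-2}\sup_{s\leq t}|Z_{s}|^{2}$ and, by It\^o's formula,
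$$
\bar H_{t}=\int_{0}^{t}(|Z_{s}|^{2}-1)\,ds=-\frac{|Z_{t}|^{2}}{2n^{2}}+\frac1n\int_{0}^{t}Z^{k}_{s}\,dw^{k}_{s}.
$$
Define $\tau=4\wedge\inf\{t:|Z_{t}|\geq\ell\ \text{or}\ |\bar H_{t}|\geq\ell^{2}/n\}$. The process $Z_{t/n^{2}}$ is an Ornstein-Uhlenbeck process whose law does not depend on $n$, so $P(\sup_{t\leq4}|Z_{t}|\geq\ell)\leq Nn^{2}e^{-\ell^{2}/N}$. Also $E|Z_{t}|^{2}\leq1$. Hence $P(\tau<4)\to0$. For $t\leq\tau$,
\begin{equation}\label{bds}
|Y|\leq\ell,\quad|Y'|\leq n\ell,\quad|H|+|H'|\leq N\ell^{2}/n,\quad|H''|\leq N\ell^{2}.
\end{equation}
We set
$$
a=1-2\varepsilon_{1}bYI_{t\leq\tau}.
$$
Then $\|a_{t}-1\|_{C^{\beta_{1}}}\leq N\ell n^{\beta_{1}-\gamma_{1}}$ and $\|\sigma\|_{C^{\beta_{2}}}\leq Nn^{\beta_{2}-\gamma_{2}}$, which gives \eqref{small}. For large $n$ we have $a\geq3/4$ and $|\sigma|^{2}\leq1/4$. For each $n$, all $x$-derivatives of the coefficients are bounded. Thus \eqref{eqn} has a unique periodic solution $u$, which is smooth in $x$, and $|u|\leq\max|V_{0}|$ by the maximum principle (see \cite{Kr99}).

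{\em Step 2. An approximate solution.} Put $c=bV'$ and
$$
\tilde u=V+\varepsilon_{2}n^{-1}YV'+cH .
$$
Then $\tilde u_{0}=V_{0}$ and $g^{k}[\tilde u]=\sigma^{k}V'$. By \eqref{bds}, for $t\leq\tau$,
$$
\tilde u=V+O(\ell^{2}/n),\quad\tilde u'=V'+O(\varepsilon_{2}\ell^{2}),
$$
$$
\tilde u''=V''+\varepsilon_{2}n^{-1}Y''V'+cH''+O(\varepsilon_{2}\ell^{2})=-n\varepsilon_{2}YV'+O(\ell^{2}).
$$
In particular, $(a-1)\tilde u''=2cY^{2}+O(\varepsilon_{1}\ell^{3})$. The coefficient of $dt$ in $d\tilde u$ equals
$$
V''+c+\varepsilon_{2}n^{-1}Y''V'+c(H''+2Y^{2}-1)+O(\ell^{2}/n)=\tilde u''+2cY^{2}+O(\varepsilon_{2}\ell^{2}).
$$
Consequently $e=\tilde u-u$ satisfies $e_{0}=0$ and, for $t\leq\tau$,
$$
de=(ae''+F)\,dt+(\sigma^{k}e'+G^{k})\,dw^{k}_{t},
$$
where $|F|\leq N(\varepsilon_{1}+\varepsilon_{2})\ell^{3}$ and $|G|\leq N\varepsilon_{2}^{2}\ell^{2}$.

{\em Step 3. The error.} The $L_{2}$ estimate is of no use here, because $a'$ is large. We use instead a norm whose exponent is comparable to the bound for $|a'|^{2}$. Let $p$ be the smallest even integer with $p\geq\ell^{2}/\varepsilon_{2}^{2}$. Then, for $t\leq\tau$,
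$$
|a'|^{2}\leq Np,\quad|F|+p^{1/2}|G|\leq\varepsilon:=N(\varepsilon_{1}+\varepsilon_{2})\ell^{3}.
$$
By It\^o's formula and integration by parts, the coefficient of $dt$ in $d\int e^{p}\,dx$ is at most
$$
\int\big[-p(p-1)(a-|\sigma|^{2})e^{p-2}|e'|^{2}+p|e|^{p-1}(|a'|\,|e'|+|F|)+p^{2}e^{p-2}|G|^{2}\big]\,dx .
$$
Since $a-|\sigma|^{2}\geq1/2$, Young's inequality bounds this by
$$
\int\big[|a'|^{2}e^{p}+p\varepsilon|e|^{p-1}+p\varepsilon^{2}e^{p-2}\big]\,dx\leq Np\int(e^{p}+\varepsilon^{p})\,dx .
$$
Gronwall's inequality gives $E\int e^{p}_{t\wedge\tau}\,dx\leq N^{p}\varepsilon^{p}$ for $t\leq4$, and hence
$$
E\int e^{2}_{t\wedge\tau}\,dx\leq N\varepsilon^{2}\to0 .
$$
The functions $u$ and $V$ are uniformly bounded, $\tilde u-V=O(\ell^{2}/n)$ for $t\leq\tau$, and $P(\tau<4)\to0$. The first assertion follows.

{\em Step 4.} Take $V_{0}=\sin x$ and $b=B\sin2x$ with a constant $B$. Then $V_{t}(x)=E\sin X_{t}$, where
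$$
dX_{t}=B\sin(2X_{t})\,dt+\sqrt2\,dw^{1}_{t},\quad X_{0}=x.
$$
The stable zeros of the drift are the points $\pi/2+j\pi$. For $t>0$ and $0<|x|<\pi$, the variable $X_{t}$ tends to $(\pi/2)\sign x$ in probability as $B\to\infty$ (after a change of time this is a small noise limit, see \cite{FW}). So $V\to\sign(\sin x)$ boundedly and almost everywhere. For each integer $B$ we apply the first assertion with a sufficiently large $n$, and this produces the required sequence. The theorem is proved.

\begin{remark}
The linearity of $L$ matters as much as its being nonrandom. Fix $\varepsilon_{0}\in(0,1/2)$, take the above $\sigma^{n}$, and let $v^{n}\in\cW$ be a periodic solution of the Bellman equation
$$
dv=(v''+\varepsilon_{0}|v''|)\,dt+\sigma^{nk}v'\,dw^{k}_{t},\quad v_{0}=\sin x,
$$
whose coefficients are nonrandom. The coefficient $\sigma^{n}$ does not depend on $b$. For each $b$ we have $|a^{n}-1|\leq\varepsilon_{0}$ when $n$ is large, and then $v^{n}\geq u^{n}$ by the maximum principle. Taking $b=B\cos x$ with large $B$, we see that $(1-v^{n}_{t})_{+}\to0$ in $L_{2}(\Omega\times(0,2\pi))$ for every $t>0$. Thus a noise that tends to zero in $C^{\beta}$, for any prescribed $\beta<1$, can raise the solution instantly to the maximum of its initial values.
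\end{remark}

\begin{thebibliography}{mm}

\bibitem{ASV} A. Agresti, M. Sauerbrey, and M. Veraar, {\em A stochastic flow approach to De Giorgi-Nash-Moser estimates for SPDEs with smooth transport noise\/}, arXiv:2511.12692.

\bibitem{Bu} D.L. Burkholder, {\em Distribution function inequalities for martingales\/}, Ann. Probab., Vol. 1 (1973), 19--42.

\bibitem{DG15} K. Dareiotis and M. Gerencs\'er, {\em On the boundedness of solutions of SPDEs\/}, Stoch. Partial Differ. Equ. Anal. Comput., Vol. 3 (2015), 84--102.

\bibitem{DG17} K. Dareiotis and M. Gerencs\'er, {\em Local $L_{\infty}$-estimates, weak Harnack inequality, and stochastic continuity of solutions of SPDEs\/}, J. Differential Equations, Vol. 262 (2017), 615--632.

\bibitem{DKL} H. Dong, N.V. Krylov, and X. Li, {\em On fully nonlinear elliptic and parabolic equations with VMO coefficients in domains\/}, St. Petersburg Math. J., Vol. 24 (2013), 39--69.

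\bibitem{Es} L. Escauriaza, {\em Bounds for the fundamental solutions of elliptic and parabolic equations in nondivergence form\/}, Comm. Partial Differential Equations, Vol. 25 (2000), 821--845.

\bibitem{FS} E.B. Fabes and D.W. Stroock, {\em The $L^{p}$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations\/}, Duke Math. J., Vol. 51 (1984), 997--1016.

\bibitem{FW} M.I. Freidlin and A.D. Wentzell, ``Random perturbations of dynamical systems'', Springer, 1984.

\bibitem{HWW} E.P. Hsu, Y. Wang, and Z. Wang, {\em Stochastic De Giorgi iteration and regularity of stochastic partial differential equations\/}, Ann. Probab., Vol. 45 (2017), 2855--2866.

\bibitem{Kr80} N.V. Krylov, ``Controlled diffusion processes'', Springer, 1980.

\bibitem{Kr99} N.V. Krylov, {\em An analytic approach to SPDEs\/}, pp. 185--242 in ``Stochastic partial differential equations: six perspectives'', Math. Surveys Monogr., Vol. 64, AMS, 1999.

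\bibitem{Kr11} N.V. Krylov, {\em On the It\^o-Wentzell formula for distribution-valued processes and related topics\/}, Probab. Theory Related Fields, Vol. 150 (2011), 295--319.

\bibitem{Kr12} N.V. Krylov, {\em Some $L_{p}$-estimates for elliptic and parabolic operators with measurable coefficients\/}, Discrete Contin. Dyn. Syst. Ser. B, Vol. 17 (2012), 2073--2090.

\bibitem{KS} N.V. Krylov and M.V. Safonov, {\em A certain property of solutions of parabolic equations with measurable coefficients\/}, Izv. Akad. Nauk SSSR Ser. Mat., Vol. 44 (1980), 161--175.

\bibitem{KNP} S.B. Kuksin, N.S. Nadirashvili, and A.L. Piatnitski, {\em H\"older estimates for solutions of parabolic SPDEs\/}, Theory Probab. Appl., Vol. 47 (2003), 157--164.

\bibitem{Ne} J. Neveu, {\em Sur l'esp\'erance conditionnelle par rapport \`a un mouvement brownien\/}, Ann. Inst. H. Poincar\'e Sect. B, Vol. 12 (1976), 105--109.

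\end{thebibliography}

\end{document}
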